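\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\hM}{\widehat M}
\newcommand{\eps}{\epsilon}

\title[Robust transitivity without Anosov flows]{Robustly transitive diffeomorphisms on the product of a surface and a circle}
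\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $\Sigma_g\times S^1$ carries a $C^1$-robustly transitive diffeomorphism for every sufficiently large genus $g$. These manifolds have no Anosov flow, even in a finite cover, and no transitive partially hyperbolic diffeomorphism with three invariant bundles. Thus the classification of partially hyperbolic diffeomorphisms of $3$-manifolds by Anosov flows does not extend to robustly transitive diffeomorphisms, even at the level of the underlying manifolds. The examples have a robustly minimal unstable foliation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is \emph{transitive} if it has a dense orbit, and \emph{robustly transitive} if every diffeomorphism $C^1$-close to it is transitive. When $M$ has dimension three, we call $f$ \emph{partially hyperbolic} if, after possibly replacing $f$ by $f^{-1}$, there are a continuous invariant splitting $TM=E^{cs}\oplus E^u$ with $\dim E^u=1$ and an integer $n>0$ such that
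\[ \|Df^n|_{E^u(x)}\|>\max\{1,\|Df^n|_{E^{cs}(x)}\|\}\qquad\text{for all }x\in M. \]
If both $f$ and $f^{-1}$ have such a splitting, then $TM=E^s\oplus E^c\oplus E^u$, and we call $f$ \emph{strongly partially hyperbolic}. Much of the interest in these notions comes from the following result of D\'iaz, Pujals and Ures.

\begin{theorem}[\cite{DPU}, see also \cite{BDP}]\label{t.DPU}
A robustly transitive diffeomorphism of a closed $3$-manifold is partially hyperbolic.
\end{theorem}

Strongly partially hyperbolic diffeomorphisms are governed by Anosov flows. Barthelm\'e, Fenley, Frankel and Potrie \cite{BFFP} proved that on a Seifert manifold, those homotopic to the identity have an iterate which is a discretized Anosov flow, and they obtained a dichotomy on hyperbolic manifolds. The examples of \cite{BGP,BGHP} led to the broader class of collapsed Anosov flows \cite{BFP,BM}. Fenley and Potrie then completed the classification in the transitive case.

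\begin{theorem}[\cite{FP}]\label{t.FP}
Let $M$ be a closed $3$-manifold whose fundamental group has exponential growth. Every transitive strongly partially hyperbolic diffeomorphism of $M$ is a collapsed Anosov flow. In particular, if there is one, then $M$ carries an Anosov flow.
\end{theorem}

Theorem \ref{t.DPU} provides two bundles and Theorem \ref{t.FP} requires three. So these results leave open the problem of deciding which $3$-manifolds carry robustly transitive diffeomorphisms, see \cite[\S1.4]{HP} and \cite[Question 1]{Po}. Robustly transitive examples with only two bundles have long been known \cite{BV}. However, to our knowledge all previous examples, including those of \cite{Ma,BD,BV,BGP,BGHP}, live on manifolds which have virtually nilpotent fundamental group or carry an Anosov flow. One could therefore hope that the third bundle makes no difference to the list of manifolds. We show that it does. Write $\Sigma_g$ for the closed orientable surface of genus $g$.

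\begin{thmintro}\label{t.A}
For every sufficiently large $g$, the manifold $\Sigma_g\times S^1$ carries a robustly transitive $C^\infty$ diffeomorphism.
\end{thmintro}

For $g\ge2$, no finite cover of $\Sigma_g\times S^1$ carries an Anosov flow \cite{Gh} or a transitive strongly partially hyperbolic diffeomorphism \cite{HPS}. Theorem \ref{t.A} follows from a more precise statement.

\begin{thmintro}\label{t.B}
For every sufficiently large $g$ there is a non-empty $C^1$-open set of diffeomorphisms of $\Sigma_g\times S^1$, each of which has a partially hyperbolic splitting $E^{cs}\oplus E^u$ whose unstable foliation is minimal. In particular, each of them is topologically mixing.
\end{thmintro}

\section{Outline and discussion}

We construct a smooth map $f$ which is not invertible, but is \emph{approximable}, meaning that it is a $C^1$-limit of diffeomorphisms. The open set in Theorem \ref{t.B} consists of all diffeomorphisms sufficiently $C^1$-close to $f$.

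\subsection{Sheets and necks}
The product $\Sigma_g\times S^1$ is a fibered connected sum of unit tangent bundles with alternating orientations. We call the summands \emph{sheets} and the regions joining them \emph{necks}. On a sheet, $f$ is a map in a pseudo-Anosov mapping class followed by the time-$P$ map of the geodesic flow, with $P$ large. This part is built in \S\ref{s.global}.

The weak stable foliations of the sheets extend across a neck, but the geodesic flow acquires two circles of saddles there. The flow does not expand these circles, and it flattens nearby unstable curves onto the weak stable foliation. In \S\ref{s.neck} we change the dynamics near the saddles so that unstable curves are expanded and leave the neck at prescribed levels. They must then be tilted away from the foliation, and this is the role of the mapping class.
\begin{itemize}
\item[$(\star)$] The levels at which unstable curves leave the neck are moved up by the action of the mapping class on the circle at infinity. The levels at which they enter are moved down.
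\end{itemize}
In \S\ref{s.model} we use $(\star)$ to obtain an invariant cone field, and we show that an orbit passes through an isolated neck only once. The closed manifolds are assembled in \S\ref{s.closed}.

\subsection{Minimality}
The map $f$ also has the following property.
\begin{itemize}
\item[$(\star\star)$] Away from the necks, at every point either $f$ contracts all directions transverse to the unstable cone, or the Jacobian of $f$ vanishes.
\end{itemize}
For a diffeomorphism close to $f$, almost every backward orbit spends little time where the Jacobian is small. Hence a closed set saturated by unstable leaves is the whole manifold as soon as its iterates are dense at a fixed scale. We prove this density in \S\ref{s.minimal} by counting in the deck groups of the sheets.

\subsection{What remains open}
Our examples are not homotopic to the identity, we do not make them volume preserving, and we do not estimate the genus. In particular the following is not addressed.

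\begin{question}
Does a closed hyperbolic $3$-manifold with a robustly transitive diffeomorphism carry an Anosov flow?
\end{question}

\subsection{Remarks and references}
Lemma \ref{l.k} is the $h$-transversality construction of Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}, in a variant which they attribute to Flaminio, with added control at infinity. The alternating fixed points of a pseudo-Anosov map at infinity are used in \cite{BGHP,BFFP} to analyze the merging of center stable leaves. Here they serve to construct a map. The folded unstable curves and the sign condition $(\star)$ were suggested by the example of Rodriguez Hertz, Rodriguez Hertz and Ures on the $3$-torus \cite{HHU}. The use of volume estimates to bound the time spent in a bad region goes back to Bonatti and Viana \cite{BV}.

\smallskip
\noindent\textbf{Convention.} Choices are made in the following order: the local data of \S\ref{s.neck}; a small number $h$; a large number $K$; the maps of \S\ref{s.global}; constants $\eps$, $R_0$, $r$; the time $P$; finite covers; a neighborhood of $f$. The letters $C,c$ denote positive constants which may change from line to line, but never depend on $P$ or on the covers.

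\section{Pseudo-Anosov maps and the geodesic flow}\label{s.global}

\subsection{Coordinates}
Let $T=T^1\HH$. Fix $o\in\HH$ and identify $\partial\HH$ with $\R/2\pi\Z$ using the angle at $o$. Let $\cG_s$ be the geodesic flow and $Y$ its generator, and let $U$ and $S$ generate the unstable and stable horocycle flows. We declare $Y,U,S$ orthonormal.

For $q\in T$, let $z(q)$ be its forward endpoint, $\theta(q)$ the antipode of its backward endpoint, and $b=z-\theta\in(-\pi,\pi)$. Let $t(q)$ be the value at the footpoint of $q$ of the Busemann function of the backward endpoint, normalized to vanish at $o$ and to increase along the flow. Then $(t,b,z)$ are global coordinates, the fiber over $o$ is $\{t=b=0\}$, and $\cG_s$ adds $s$ to $t$. Put $\tau=t-2\log\cos(b/2)$.

The weak stable foliation $\cF$ is given by the levels of $z$, the stable horocycles by the levels of $(\tau,z)$, and the unstable horocycles by the levels of $(t,\theta)$. With suitable orientations, the coframe dual to $(Y,U,S)$ is
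\begin{equation}\label{e.coframe}
Y^*=dt-\tan(b/2)\,d\theta,\qquad \alpha=\frac{e^t\,dz}{2\cos^2(b/2)},\qquad S^*=\frac{e^{-t}\,d\theta}{2},
\end{equation}
and $d\tau=Y^*+\tan(b/2)\,dz$.

A vector $v\neq0$ is \emph{$K$-steep} if $|v|\le K\alpha(v)$, and \emph{$\eps$-unstable} if $|v-\alpha(v)U|\le\eps\alpha(v)$. For $s\ge0$, the map $D\cG_s$ multiplies $\alpha$ by $e^s$ and takes $K$-steep vectors to $Ke^{-s}$-unstable ones.

Write $|q|$ for the distance from $o$ to the footpoint of $q$. Call $q$ \emph{outward} if it makes an angle less than $1$ with the direction pointing away from $o$. Points with $|b|\le1$ and $t\ge3$ are outward. Call $q$ \emph{$C$-radial} if its footpoint is within distance $C$ of the ray from $o$ to $z(q)$. In that case $\tau(q)\ge|q|-2C$, and the angle between $\cG_s(q)$ and the direction pointing away from $o$ tends to $0$ as $s\to\infty$, uniformly in $q$. Finally, put
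\[ V=\{|t|\le8,\ |b|\le1\},\qquad \cS=\{t\le2,\ |b|\le\tfrac12\}. \]

\subsection{A symmetric pseudo-Anosov map}

\begin{lemma}\label{l.phi}
For arbitrarily large $n$ there are a closed hyperbolic surface $\Sigma=\Gamma\backslash\HH$ and a pseudo-Anosov map of $\Sigma$ with a lift $\varphi$ fixing $o$, whose boundary map $\partial\varphi$ has exactly $4n$ fixed points. They are equally spaced, and alternately repelling and attracting.
\end{lemma}

\begin{proof}
Take a finite characteristic cover of the once punctured square torus and fill in the punctures. By residual finiteness, the common ramification index $n$ can be arbitrarily large. Let $\Sigma$ be this surface with its conformal hyperbolic metric, and let $o$ project to a ramification point.

Lift $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ to a map $\varphi$ fixing $o$ and each of the $4n$ stable and unstable prongs at $o$. The fixed points of $\partial\varphi$ are the endpoints of these prongs, and they are alternately repelling and attracting \cite{CB}. The quarter turn of the torus conjugates the matrix to its inverse. It has a lift which fixes $o$ and turns the flat cone by $\pi/2$. This lift is conformal, so it is the hyperbolic rotation by $\pi/2n$. It conjugates $\varphi$ to $\varphi^{-1}$, and so it permutes the $4n$ fixed points.
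\end{proof}

Put $h=\pi/2n$, which we assume is less than $1/100$, and $\zeta=z/h\in\R/4n\Z$. Choose the origin so that the repelling points are the even integers, and let $|\zeta|_2$ denote the distance from $\zeta$ to $2\Z$. After replacing $\varphi$ by a power, it acts trivially on $H_1(\Sigma;\Z/2)$ and
\begin{equation}\label{e.drift}
|\partial\varphi(\zeta)|_2\ge0.9\quad\text{whenever}\quad|\zeta|_2\ge0.1 .
\end{equation}
Note that $\partial\varphi$ moves $z$ by less than $h$. We write $N=\Gamma\backslash T$, and $\varphi_*$ for the automorphism of $\Gamma$ induced by $\varphi$.

\subsection{Transversality}

\begin{lemma}\label{l.k}
Given $K\geq1$ and $\delta>0$, there is an orientation preserving diffeomorphism $k$ of $T$, with $k\gamma=\varphi_*(\gamma)k$ for all $\gamma\in\Gamma$, such that:
\begin{enumerate}
\item $\alpha(Dk\,v)>0$ for every $K$-steep $v$, and $S^*(Dk^{-1}S)>0$;
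\item seen from the footpoint of any $q$, the forward endpoint of $q$ is within angle $\delta$ of the image under $\partial\varphi^{-1}$ of the forward endpoint of $k(q)$. Likewise, the backward endpoint of $q$ is within angle $\delta$ of the image under $\partial\varphi$ of the backward endpoint of $k^{-1}(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the circles at infinity of all hyperbolic metrics on $\Sigma$ with $\partial\Gamma$. Consider orientation preserving $\Gamma$-equivariant diffeomorphisms $\iota$ between the unit tangent bundles of the universal cover for two such metrics. Call $\iota$ \emph{good} if $\alpha(D\iota\,U)>0$, if $S^*(D\iota^{-1}S)>0$, and if the forward endpoint of $\iota(q)$ is never the backward endpoint of $q$. By cocompactness these conditions hold uniformly.

The last condition implies that, seen from the footpoint of $q$, the forward endpoint of $\iota\cG_s(q)$ converges uniformly to that of $q$ as $s\to\infty$. The symmetric statement holds for $\iota^{-1}\cG_{-s}$. Since $D\cG_s$ pushes steep vectors towards $U$, and $D\cG_{-s}$ acts symmetrically, it follows that $\iota_2\cG_s\iota_1$ is good whenever $\iota_1,\iota_2$ are good and $s$ is large.

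Replace $\varphi$ by an isotopic diffeomorphism, and join the metric to its pullback under $\varphi$ by a smooth path of hyperbolic metrics. For nearby metrics on the path, rescaling of vectors is good, by continuity. So there is a good map between the ends of the path. Let $k_0$ be its composition with $D\varphi$. Then $k=\cG_sk_0\cG_s$ works for large $s$.
\end{proof}

The number $K$ will be fixed in \S\ref{s.model}, in terms of $h$. Put $z_1=z\circ k$. We take $\delta$ small, in particular so that
\begin{equation}\label{e.z1}
|z_1-\partial\varphi(z)|\le h/100\quad\text{on }V .
\end{equation}
On footpoints, $k$ is at bounded distance from the quasi-isometry $\varphi$. By (2) and the Morse lemma, there is $C$ such that
\begin{equation}\label{e.radial}
k\text{ takes outward points to $C$-radial points.}
\end{equation}

\subsection{Collapsing area}
The foliation $\cF_1=k^{-1}\cF$ is transverse to all $K$-steep vectors. Hence there is $C_{\cF}$ with the following property: a complete $K$-steep curve passing at a sufficiently small distance $d$ from a point $q$ meets $\cF_1(q)$ within leafwise distance $C_{\cF}d$ of $q$.

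\begin{lemma}\label{l.B}
There are a non-empty compact set $G\subset N$ and an approximable map $B$ of $N$, with a lift to $T$ which preserves $z$ and commutes with $\Gamma$, such that:
\begin{enumerate}
\item $\det D(Bk)=0$ outside $G$;
\item $|Y^*(D(Bk)w)|\le|w|/(40C_{\cF})$ for $w$ tangent to $\cF_1$ in a neighborhood of $G$.
\end{enumerate}
For every $R$ there is an approximable map $B_R$ of $T$ which preserves $z$, is the identity on $\{|q|\le R\}$, and equals $B$ outside a compact set. Its displacement and derivative are bounded independently of $R$.
\end{lemma}

\begin{proof}
Let $B'$ be a diffeomorphism supported in a foliated box of $\cF$, preserving each plaque, and equal to a leafwise homothety of very small ratio near a closed ball $D$. Put $G=k^{-1}(D)$.

The flow $H_s$ of $S$ on $N$ is minimal \cite{He}. So there are a finite partition of unity $\{\chi_i\}$ and times $s_i$ such that $H_{s_i}(\operatorname{supp}\chi_i)\subset B'(D)$. Set
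\[ \vartheta=-\sum_i\int_0^{s_i}\chi_i\circ H_{-s}\,ds,\qquad B''(q)=H_{\vartheta(q)}(q),\qquad B=B''B'. \]
The Jacobian of $B''$ is $1+S\vartheta=\sum\chi_i\circ H_{-s_i}$, which is non-negative and vanishes outside $B'(D)$. This gives (1). Replacing $\vartheta$ by $(1-\eps)\vartheta$ gives diffeomorphisms converging to $B''$. As $B''$ preserves each stable horocycle, it preserves $Y^*|_{T\cF}$, which gives (2).

In $T$, the map $B'$ is a product of disjointly supported maps, and each $\chi_i$ is a sum of compactly supported functions. To obtain $B_R$, omit the finitely many factors of $B'$ and terms of $\vartheta$ whose support meets $\{|q|\le R\}$. The function $1+S\vartheta$ remains non-negative.
\end{proof}

\subsection{A normal form near the fiber over $o$}

\begin{lemma}\label{l.k1}
There is a map $k_1=B_Rk'$, where $k'$ is a diffeomorphism equal to $k$ outside a compact set and $z\circ k'=z_1$, such that:
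\begin{enumerate}
\item on $V$, the map $k_1$ equals $k'$ and preserves $t$ and $\theta$;
\item if $k_1(q)\in\cS$, then $|d\theta(Dk_1U)|\le dz(Dk_1U)$ at $q$;
\item if $k_1(q)\in\cS$, then $q\notin\{t>8,\,|b|\le1\}$, and if also $t(k_1(q))\ge-8$, then $q\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l.k}, along an unstable horocycle $z_1$ has positive derivative and runs once through the circle minus $\partial\varphi(\theta+\pi)$. So $(t,\theta,z_1)$ are global coordinates, and $V'=\{|t|\le9,\,|z_1-\theta|\le\frac32\}$ is a compact neighborhood of $V$. Symmetrically, put $\theta_1=\theta\circ k^{-1}$ and $b_1=z-\theta_1$. Along each stable horocycle $b_1$ is a function of $b$ with positive derivative, and its range contains $[-3,3]$.

Increasing functions form a convex set. So a partition of unity gives a smooth function $b_2$ which equals $b_1$ where $|b_1|\le2$, and which on each stable horocycle is a compactly supported diffeomorphism of the interval $b\in(-\pi,\pi)$, with locally uniform support. Let $D$ be large, so that in particular $|\tau\circ k|<D$ on $V'$. Let $\chi\colon\R\to[0,1]$ have compact support, with $\chi=1$ on $[-D,D]$ and $|\chi'|\le1$. In the coordinates $(\tau,b,z)$, define the compactly supported diffeomorphism
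\[ \Theta_1(\tau,b,z)=\big(\tau,\ \chi(\tau)b_2+(1-\chi(\tau))b,\ z\big). \]
Then $\theta\circ\Theta_1k=\theta$ wherever $|\tau\circ k|\le D$ and $|z_1-\theta|\le2$. There $\Theta_1k$ takes the level curves of $(\theta,z_1)$ to orbits of $Y$, and it does so increasingly in $t$ because it preserves orientation. Hence there is a compactly supported diffeomorphism $\Theta_2$, preserving each orbit of $Y$, such that $k'=\Theta_2\Theta_1k$ preserves $t$ and $\theta$ on $V'$.

We check (2) and (3) for $k'$. Suppose that $k'(q)\in\cS$. If $t(k'(q))\ge-9$, then $q\in V'$, and both statements are clear. Otherwise $\Theta_1k(q)$ precedes $\Theta_1k(V')$ on its orbit, so $\tau(k(q))<D$. If $\tau(k(q))\ge-D$, then $t(q)<-9$ and $d\theta(Dk'U)=0$, as required.

Suppose that $\tau(k(q))<-D$. For large $D$, \eqref{e.radial} shows that $q$ is not outward, which gives (3). By Lemma \ref{l.k}(2) we have $|b_1-b|\le\frac1{10}$ on $\{\tau\le-D,\,|b|\le1\}$. By monotonicity $k(q)$ lies in this set, and there $\theta\circ\Theta_1=\chi\theta_1+(1-\chi)\theta$. The vector $w=Dk\,U$ satisfies $d\theta_1(w)=0$, $|w|\le C$ and $dz(w)\ge ce^D$, with constants independent of $D$. So for large $D$,
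\[ |d\theta(Dk'U)|\le|d\theta(w)|+\tfrac1{10}|d\tau(w)|\le C+\tfrac1{10}dz(w)\le dz(w). \]

Finally take $R$ large. If $|k_1(q)|\le R/2$, then $k_1=k'$ near $q$. At the other points of $\cS$ we have $t\le-R/2+C$. The vector $Dk_1U$ is $C$-steep with $C$ independent of $R$, so at such points \eqref{e.coframe} gives $|d\theta|\le Ce^{2t}dz\le dz$ on this vector. By \eqref{e.radial}, such points are not images of outward points.
\end{proof}

\section{Dynamics in a neck}\label{s.neck}

Nothing in this section depends on $h$ or on the maps of \S\ref{s.global}. All the maps and cones will be $4$-periodic in $\zeta$.

\subsection{The neck}\label{ss.neck}
Take two copies of the strip $\{(t,b)\}=\R\times(-\pi,\pi)$ and cut each along the \emph{slit} $\{t=0,\,|b|\le\frac14\}$. Glue $(0^-,b)$ in each copy to $(0^+,-b)$ in the other. Call the resulting surface $X$. The functions $t$ and $|b|$ are well defined on $X$.

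The ends of the slits give two cone points of angle $4\pi$, which we call the \emph{saddles}. Near each of them we use as smooth coordinates the functions $x,y$ given by
\[ t+i(|b|-\tfrac14)=10^{-5}(x+iy)^2 . \]
We call $\{|x|,|y|\le10\}$ a \emph{chart} and $\{|x|,|y|\le4\}$ a \emph{box}. Both saddles are treated in the same way, and we put $\cR=\{|x|\le5,\,|y|\le1\}$. Away from the saddles $\partial_t$ is a smooth vector field. In a chart it is a positive multiple of $x\partial_x-y\partial_y$.

Let $\hM=X\times S^1$. It consists of two copies of $T$, its \emph{sheets}, cut and glued along an annulus. We identify subsets of $X$ with their products with the circle, and we keep the names $V$ and $\cS$ for the corresponding subsets of $\hM$.

Choose a smooth $\rho\colon X\to[0,3]$ such that $Q=\{\rho=0\}$ and $A=\overline{\{\rho<3\}}$ satisfy:
\begin{itemize}
\item $Q$ is a neighborhood of the slit, of the boxes, and of the parts $t\ge-5$ of the incoming separatrices of $\partial_t$;
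\item $A\subset\{-6<t<1,\ |b|<\frac13\}$, and $A$ meets the outgoing separatrices only in $\cR$;
\item on $\{|x|\le10,\,|y|\le1\}$, $\rho$ is a non-decreasing function of $|x|$, which is less than $3$ exactly when $|x|<5$.
\end{itemize}
Outside a small neighborhood of the slit and the boxes, contained in $Q$, we keep the metric and the form $\alpha$ of $T$. We extend them to $\hM$ so that $\alpha$ is a positive multiple of $dz$, equal to $dz$ on the boxes. Steep vectors are then defined everywhere.

Let $Y_0$ be a smooth vector field on $X$ which equals $x\partial_x-y\partial_y$ on the charts. Elsewhere we require it to be a non-negative multiple of $\partial_t$, non-zero on $\{|t|\le6,\,|b|\le\frac12\}$, and supported in $\{|t|<6.5,\,|b|<0.6\}$. Let $L$ be its time-$\log\lambda$ map. The function $t$ increases along non-constant orbits, and there are no saddle connections. So for all large $\lambda$:
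\begin{enumerate}[label=(L\arabic*)]
\item $\{t\ge-5\}\cap L^{-1}(\cS)$ is a compact subset of $\operatorname{int}Q$, disjoint from $\{|b|\le\frac15\}$;
\item $L(Q)\subset\{t>-\frac12\}$, and $L(Q)\cap A\subset\{|x|\le5,\,|y|\le\frac12\}$;
\item if $L(q)\in\{|x|\le5,\,|y|\le1/\lambda\}$, then $q$ is in a box. If $q\in Q$ is in a chart and $L(q)\in A$, then $L(q)=(\lambda x,y/\lambda)$.
\end{enumerate}

\subsection{The map near the saddles}
Let $p(\zeta)=(-1)^j$ for $\zeta\in[2j,2j+2)$. Choose the following smooth functions.
\begin{itemize}
\item $E(\zeta)$ is a non-decreasing function of $|\zeta|_2$, equal to $1$ for $|\zeta|_2\le0.1$ and to $10$ for $|\zeta|_2\ge0.2$.
\item $\eta_\infty$ is an odd diffeomorphism of $\R$ commuting with $\zeta\mapsto\zeta+2$, with $\eta_\infty(\zeta)=2\zeta$ for $|\zeta|\le0.4$. It fixes every integer.
\item $\eta_\pm$ commutes with $\zeta\mapsto\zeta+4$. It equals $\eta_\infty$ outside the intervals $[2j-0.1,\,2j+2.1]$ with $(-1)^j=\pm1$, and has derivative at least $1.05$ on them. This is possible because $2.4/2.2>1.05$. On these intervals $|\eta_\pm(\zeta)-\zeta|\le0.1$.
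\item $\chi_\pm\colon\R\to[0,1]$ equals $1$ within $0.05$ of $\pm1$ and vanishes at distance at least $0.1$ from $\pm1$.
\item $\mu$ is an odd increasing diffeomorphism of $\R$ whose fixed points are $0$ and $\pm1$, with $\mu'\le1.01$ at each of them. Also $\mu(0.95)<0.3$, $\mu(1.05)>1.7$, and $\mu(\nu)=\nu+4$ for $\nu\ge3$.
\item $\sigma\colon\R\to[0,1]$ is supported in $(-1,1)$, and $\sigma(0)=1$.
\item $\ell$ is non-decreasing, with $\ell(y)=0$ for $|y|\le1$ and $\ell(y)=y$ for $|y|\ge2$.
\item $\psi$ is a non-increasing function of the absolute value, equal to $1$ on $[-3,3]$ and supported in $(-4,4)$.
\end{itemize}

In a chart we introduce coordinates $(\nu,y,\zeta)$ by
\begin{equation}\label{e.nu}
x=p(\zeta)+(\nu-p(\zeta))\,E(\zeta)^{\sigma(\lambda y)} .
\end{equation}
This is smooth, since $E=1$ near the discontinuities of $p$. Let $\cV$ be the vector field on $A$ which is $\partial_\zeta$ in these coordinates in the charts, and is the usual $\partial_\zeta$ elsewhere. It differs from the usual $\partial_\zeta$ only where $|y|<1/\lambda$. It will model the unstable direction. Put
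\[ \eta(\nu,\zeta)=\eta_\infty(\zeta)+\sum_\pm\chi_\pm(\nu)\big(\eta_\pm(\zeta)-\eta_\infty(\zeta)\big),\qquad
\xi=p(\eta)+(\mu(\nu)-p(\eta))\,E(\eta)^{\sigma(\ell(y))}. \]
On a box $|\nu|\le4$, so $|\xi|<100$. We now fix $\lambda>100$ satisfying (L1)--(L3).

\begin{lemma}\label{l.numbers}
In a box the following hold.
\begin{enumerate}
\item If $|x|\ge2$, then $\eta=\eta_\infty(\zeta)$.
\item If $|x|\ge3$, then $|\xi|>6$ and $\xi$ has the sign of $x$.
\item If $y=0$ and $|\xi|\le5$, then $\partial_\zeta\eta(\nu,\zeta)\ge1.05$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\eta\ne\eta_\infty$, then $|\nu-(-1)^j|<0.1$ and $\zeta\in[2j-0.1,2j+2.1]$ for some $j$. By \eqref{e.nu}, $|x-(-1)^j|<1$.

(2) If $|y|\ge1$ or $|\zeta|_2\le0.1$, then $\nu=x$, and $|\xi|\ge|\mu(x)|\geq7$ with the right sign. Otherwise $\sigma(\ell(y))=1$, $E(\eta)=10$ and $p(\eta)=p(\zeta)=p$. The number $\nu-p$ has the sign of $x$ and size at least $0.2$. So $\mu(\nu)-p$ has the same sign and size more than $0.7$, and $|\xi-p|>7$.

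(3) If $|\zeta|_2\le0.4$, then $\eta_\infty'$ and $\eta_\pm'$ are all at least $1.05$. If $|\zeta|_2\ge0.4$, then $|\eta|_2\ge0.3$ and $p(\eta)=p(\zeta)=p$. Thus $\xi=p+10(\mu(\nu)-p)$, and $|\xi|\le5$ forces $|\nu-p|<0.05$. Hence $\eta$ is the function $\eta_\pm$ with the sign of $p$, whose derivative at $\zeta$ is at least $1.05$.
\end{proof}

Define $J=J_2J_1$ on the boxes by
\begin{align*}
J_1(x,y,\zeta)&=\big(x+\psi(x)\psi(y)(\xi/\lambda-x),\ \ y,\ \ \eta_\infty+\psi(y)(\eta-\eta_\infty)\big),\\
J_2(x,y,\zeta)&=\big(x,\ \ y+\psi(x)(\ell(y)-y),\ \ \zeta\big).
\end{align*}
Outside the boxes let $J_1=\mathrm{id}\times\eta_\infty$ and $J_2=\mathrm{id}$.

The map $J_1$ is a diffeomorphism, because it has positive Jacobian on each slice $y=\mathrm{const}$. Indeed, where $|x|,|y|\le3$ it is $(\nu,\zeta)\mapsto(\mu(\nu),\eta)$ up to changes of coordinates. Where $|x|\ge3$ its last component depends only on $\zeta$, and where $|y|\ge3$ its first component does not depend on $\zeta$. In these two cases the first component has positive $x$-derivative, since $\psi'(x)(\xi/\lambda-x)\ge0$. The map $J_2$ is the limit of the diffeomorphisms $(1-\eps)J_2+\eps\,\mathrm{id}$. Note that $J$ preserves $Q$.

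The local model is $F_0=L\circ J\colon Q\to\hM$. Let $\Delta$ be the set of points $q$ such that $q$ and $F_0(q)$ both lie in $\{y=0,\,|x|\le3\}$.

\begin{lemma}\label{l.F0}
We have $d\zeta(DF_0\cV)>0$ on $Q$. Suppose that $q\in Q$ and $F_0(q)\in A$. Then $DF_0\cV=a\cV$ at $q$, for some $a>0$. If moreover $q\in\cR$, then $|x(q)|<3$ and
\begin{equation}\label{e.F0}
F_0(\nu,y,\zeta)=(\mu(\nu),0,\eta(\nu,\zeta))
\end{equation}
in the coordinates \eqref{e.nu}. If $y(q)=0$, then $a\ge1.05$.
\end{lemma}

\begin{proof}
The first claim holds because $\eta_\infty$ and $\eta_\pm$ have positive derivative. Suppose that $q$ is in a chart, with $|y|\le2$. By (L2), (L3) and Lemma \ref{l.numbers}(2), we have $|x|<3$ and $F_0=(\xi,\ell(y)/\lambda,\eta)$. In the coordinates \eqref{e.nu} this is $(\mu(\nu),\ell(y)/\lambda,\eta)$. With Lemma \ref{l.numbers}(3), this gives all the claims for such $q$.

For the remaining $q$, the $X$-component of $F_0$ does not depend on $\zeta$. By (L3), $\cV$ is the usual $\partial_\zeta$ at both $q$ and $F_0(q)$.
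\end{proof}

\subsection{Cones in the neck}
Closures of cones are always taken without the zero vector.

\begin{proposition}\label{p.local}
There is a continuous field $\cK$ of open convex cones on $A$, containing $\cV$, such that the following hold for $v\in\overline\cK_q$.
\begin{enumerate}
\item If $q\in Q$, then $d\zeta(DF_0v)>0$. If also $F_0(q)\in A$, then $DF_0v\in\cK$.
\item If $q\in\Delta$, then $d\zeta(DF_0v)\ge1.04\,d\zeta(v)$.
\item $|d\rho(v-d\zeta(v)\cV)|<(\min\eta_\infty')\,d\zeta(v)$.
\end{enumerate}
Moreover, a complete curve which is tangent to $\cK$ while in $A$, and which passes close enough to $\Delta$, contains a point of $\cR$ with $|x|=\frac72$.
\end{proposition}

\begin{proof}
Let $A'=Q\cap F_0^{-1}(A)$. Over $A'$ the map $DF_0$ induces a map $\bar D$ on the quotient by $\cV$. We first find a continuous norm on this quotient such that $\|\bar D\|<a$ on $A'$.

Orbits of $\mu$ spend a bounded time where $\mu'>1.02$. So $\omega=\sum_{m\ge0}1.03^{-m}(\mu^m)'$ is continuous, and $\omega(\mu(\nu))\mu'(\nu)\le1.03\,\omega(\nu)$. Start with any norm equal to $\omega(\nu)|d\nu|+|dy|$ on $\{y=0\}$. By \eqref{e.F0}, the inequality holds at the points of $A'$ with $y=0$, and hence near them. Since $F_0(A'\cap\cR)\subset\{y=0\}$, enlarging the norm away from $\{y=0\}$ makes it hold on $A'\cap\cR$. Since $F_0(A')\subset\cR$ by (L2), enlarging the norm outside $\cR$ then makes it hold on $A'$.

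Let $\cK=\{\|v\bmod\cV\|<\eps_0\,d\zeta(v)\}$. For small $\eps_0$, properties (1)--(3) follow from Lemma \ref{l.F0} and compactness. For every $\nu$, one of $p=\pm1$ has $|\nu-p|\ge1$. So by \eqref{e.nu}, the orbit of $\cV$ through a point of $\Delta$ reaches $\{|x|=4,\,y=0\}$ within time $4$. This gives the last claim for small $\eps_0$.
\end{proof}

\section{Two sheets joined by a neck}\label{s.model}

We now define a map of $\hM$ which is close to $F_0$ in the neck and equals $\cG_PBk$ on each sheet outside a compact set. Throughout, $h$ is small in terms of the data of \S\ref{s.neck}.

\subsection{Joining the neck to the sheets}
On $V$ we must interpolate between the levels $\eta_\infty(\zeta)$ and $\zeta_1=z_1/h$. We have no lower bound for the derivative of $\zeta_1$ in terms of $h$, so we use a smoothed median in place of a linear interpolation.

Let $\beta$ be smooth and convex, with $\beta(u)=0$ for $u\le-1$ and $\beta(u)-\beta(-u)=u$. Put $u=\zeta_1-\eta_\infty(\zeta)$, so that $|u|<1.1$ by \eqref{e.z1}, and set
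\[ \zeta'=\eta_\infty(\zeta)+\beta(u+\rho)-\beta(u-\rho)-\rho . \]
This is a smooth function on $V\subset\hM$. It equals $\eta_\infty(\zeta)$ on $Q$, and it equals $\zeta_1$ wherever $\rho\ge2.1$. Let $\widehat U=\partial_\zeta+h\psi_0\partial_b$, where $\psi_0\colon X\to[0,1]$ vanishes near the slit and the boxes, and equals $1$ outside a compact subset of $\operatorname{int}Q$. Where $\psi_0=1$, the field $\widehat U$ is a positive multiple of $U$.

The next lemma is where $(\star)$ is used.

\begin{lemma}\label{l.shell}
The form $d\zeta'$ is positive on $\widehat U$ and on every $K$-steep vector of $\overline\cK$.
\end{lemma}

\begin{proof}
This is clear on $Q$. Outside $Q$, put $a_\pm=\beta'(\pm u-\rho)\ge0$. Then $a_++a_-\le1$ and
\[ d\zeta'=(1-a_+-a_-)\,d\zeta_1+(a_++a_-)\,\eta_\infty'\,d\zeta+(a_+-a_-)\,d\rho . \]
By Lemma \ref{l.k}, $d\zeta_1$ is positive on $K$-steep vectors. As $d\rho(\widehat U)=O(h)$, this proves the claim for $\widehat U$. By Proposition \ref{p.local}(3), it remains to show that $(a_+-a_-)\,d\rho(\cV)\ge0$.

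The function $d\rho(\cV)$ vanishes outside $\cR$, and in $\cR$ it is
\[ \partial_x\rho\cdot(x-p)\,\sigma(\lambda y)\,E'/E . \]
Here $\partial_x\rho\cdot(x-p)\ge0$, since $\rho$ vanishes for $|x|\le4$ and does not decrease with $|x|$. If $E'\neq0$, then $0.1\le|\zeta|_2\le0.2$. By \eqref{e.drift} and \eqref{e.z1}, $\zeta_1$ is then further than $\eta_\infty(\zeta)$ in the direction of the nearest odd integer. So $u$ has the sign of $E'$. Finally $(a_+-a_-)u\ge0$, because $\beta$ is convex.
\end{proof}

Define $\kappa\colon\hM\to\hM$ as follows. A point of $V$ slides along its $\widehat U$-orbit to the level $\zeta'$. Outside $V$, let $\kappa=k_1$ on each sheet. By Lemma \ref{l.k1}(1), the two definitions agree on $V\setminus A$. Using $k'$ in place of $k_1$ gives a map $\kappa'$ with $\kappa=B_R\kappa'$. By Lemma \ref{l.shell}, $\kappa'$ is a local diffeomorphism. It equals $k$ on each sheet outside a compact set, so it is a diffeomorphism. On $V$, the map $\kappa$ preserves $t$ and moves points by $O(h)$ in $X$.

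Let $J'=J\circ(\mathrm{id}\times\eta_\infty^{-1})$, which is supported in the boxes, and put
\[ F=L\circ J'\circ\kappa . \]
On $Q$ the map $F$ does not depend on $k$. It equals $F_0$ on the boxes, and it converges to $F_0$ in $C^1$ as $h\to0$, using the coordinate $\zeta$. Points outside $Q$ are not mapped into the boxes by $\kappa$. For small $h$ we therefore have:
\begin{enumerate}[label=(F\arabic*)]
\item Proposition \ref{p.local}(1) holds for $F$, and $F(Q)\subset\{t>-1\}$.
\item If $q\in Q$ and $F(q)\in A$, then $F(q)\in\cR$. If also $q\in\cR$, then $|x(q)|<3$ and $y(F(q))=0$.
\item If $q\in\{t\ge-5,\,|b|\le1\}$ and $F(q)\in\cS$, then $q\in Q$.
\end{enumerate}
Here (F3) follows from (L1) when $t(q)\le8$. When $t(q)>8$ it follows from Lemma \ref{l.k1}(3), since $L^{-1}(\cS)\subset\cS$.

\subsection{Stopping the flow}
Fix, independently of $h$, a function $W(t,b)=w_1(t)w_2(b)$ of the following kind. The function $w_1$ is non-increasing, with $0\le w_1\le e^{-t}$. It is constant on $(-\infty,-2]$, equal to $e^{-t}$ on $[-1,1]$, and zero on $[2,\infty)$. The function $w_2$ is even with values in $[0,1]$, equal to $1$ on $[-\frac13,\frac13]$, and supported in $(-\frac12,\frac12)$.

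Let $\chi$ vanish on $(-\infty,-4]$ and equal $1$ on $[-3,\infty)$, with $0\le\chi'\le2$. Define $\Psi(t,b,z)=(t',b,z)$ by
\begin{equation}\label{e.stop}
e^{-t'}=e^{-t-P}+(1-e^{-P})\,\chi(t+P)\,W(t,b).
\end{equation}
Since $2e^2<e^3$, we have $\chi'(t+P)W<e^{-t-P}$. So the right side has negative $t$-derivative, and $\Psi$ is a diffeomorphism. It is the identity on $\{|t|\le1,\,|b|\le\frac13\}$, so it is well defined on $\hM$. It satisfies $t'\ge t$. It equals $\cG_P$ outside $\cS_P=\cS\cap\{t\ge-P-4\}$, and it maps $\cS_P$ onto $\{-4\le t\le P+2,\,|b|\le\frac12\}$. Our map is
\[ f=\Psi\circ F . \]
Outside a compact set it equals $f_0=\cG_PBk$ on each sheet. By (F1),
\begin{equation}\label{e.fF}
\text{if }q\in Q\text{ and }f(q)\in A,\text{ then }f=F\text{ near }q .
\end{equation}

\subsection{Invariant cones}
Let $\cW=\{-5<t<P+3,\ |b|<0.6\}$. This is a neighborhood of $\Psi(\cS_P)$.

\begin{definition}
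Let $\cC$ be the set of vectors $v\in T_q\hM$ such that, with strict inequalities,
\begin{enumerate}[label=(\roman*)]
\item $v$ is $K$-steep;
\item $v$ is $\eps$-unstable if $q\notin\cW$;
\item $v\in\cK$ if $q\in A$.
\end{enumerate}
\end{definition}

We take $K\ge2$ so large that $\overline\cK$ consists of $(K/2)$-steep vectors. For small $h$ we have $U\in\cK$ on $A\cap\{t\le-1\}$. So $\cC$ is open, and its fibers are non-empty convex cones. A vector of $\overline\cC$ is $K$-steep, is $\eps$-unstable if $q\notin\overline\cW$, and lies in $\overline\cK$ if $q\in\operatorname{int}A$.

\begin{proposition}\label{p.cones}
One can choose $h$, then $K$, then the maps of \S\ref{s.global}, and then $\eps$, so that $Df(\overline\cC)\subset\cC$ for all large $P$.
\end{proposition}

\begin{proof}
Let $v\in\overline\cC$ be based at $q$, and let $w=DFv$. Then $dz(w)>0$. This follows from (F1) on $Q$, from Lemma \ref{l.shell} on $\operatorname{int}A\setminus Q$, and from Lemma \ref{l.k} elsewhere. Outside a compact set $F$ is the lift of a map of $N$. So $w$ is $K_1$-steep, for some $K_1$ independent of $\eps$ and $P$.

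\smallskip
\noindent\textbf{Case 1: $F(q)\notin\cS_P$.} Then $Dfv$ is $K_1e^{-P}$-unstable, which gives (i) and (ii). If $f(q)\in A$, then $t(f(q))<-4$. There $U\in\cK$, so (iii) holds as well.

\smallskip
\noindent\textbf{Case 2: $F(q)\in\cS_P$.} Then $f(q)\in\cW$, so (ii) is vacuous. We claim that
\begin{equation}\label{e.star}
|db(w)|+|dW(w)|\le C_1\,dz(w),
\end{equation}
where $C_1$ depends only on $h$ and the local data, and does not even depend on $h$ when $q\notin Q$.

If $q\in Q$, this is clear, because $v\in\overline\cK$ and $F|_Q$ does not depend on $k$. If $q\notin Q$, then $q\notin\overline\cW$ by (F3), so $v$ is $\eps$-unstable. Also $\kappa(q)\in\cS$, and $F=L\kappa$ near $q$.

Suppose that $t(\kappa(q))\ge-8$. Then $q\in V$, and $D\kappa$ takes $U$ to a positive multiple of $U$. The map $L$ does not depend on $z$. So for small $\eps$,
\begin{equation}\label{e.X}
\text{the $X$-component of $w$ has norm at most }C_0\,dz(w),
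\end{equation}
with $C_0$ independent of $h$. This implies \eqref{e.star}. Suppose instead that $t(\kappa(q))<-8$. There $L$ is the identity and $W$ depends only on $b$. For small $\eps$, Lemma \ref{l.k1}(2) gives $|d\theta(w)|\le2\,dz(w)$, and \eqref{e.star} follows again.

On $\cS$ we have $|dt(w)|\le CK_1e^t\,dz(w)$ by \eqref{e.coframe}. Differentiating \eqref{e.stop}, we get for large $P$
\[ |d(e^{-t'})(w)|\le|dW(w)|+2e^{-t-P}|dt(w)|\le(C_1+1)\,dz(w). \]
So $w'=Dfv$ is based in $\{t\ge-4,\,|b|\le\frac12\}$ and satisfies
\begin{equation}\label{e.out}
|db(w')|\le C_1\,dz(w'),\qquad|dt(w')|\le(C_1+1)\,e^{t}\,dz(w').
\end{equation}
If $f(q)\notin A$, then \eqref{e.coframe} and \eqref{e.out} show that $w'$ is steep with a constant depending only on $C_1$. We choose $K$ larger than this constant. This is legitimate because $C_1$ does not depend on $k$.

Suppose finally that $f(q)\in A$. It suffices to prove (iii), which implies (i). If $q\in Q$, it follows from \eqref{e.fF} and (F1). Let $q\notin Q$. If $t(f(q))>-1$, then $w'=w$ and \eqref{e.X} applies. Otherwise $f(q)$ is outside the charts and \eqref{e.out} applies. In both cases the $X$-component of $w'$ has norm at most $C\,dz(w')=Ch\,d\zeta(w')$, with $C$ independent of $h$. As $\kappa(q)$ is not in a box, (L3) shows that $\cV$ is the usual $\partial_\zeta$ at $f(q)$. So $w'\in\cK$ if $h$ is small.
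\end{proof}

\subsection{Orbits pass through the neck once}
Let $\Omega_0=\{|q|\le R_0\}$, where $R_0$ is large and independent of $P$. In particular $\Omega_0$ contains the $1$-neighborhoods of $V$ and of the set where $F\neq Bk$. Let $r>0$ be small and independent of $P$. Further smallness conditions on $r$ appear in \S\ref{s.minimal}. Put
\begin{align*}
\Omega_1&=\{q\notin\Omega_0\ :\ Bk(q)\in\{-P-6\le t\le3,\ |b|\le1\}\},\\
\Omega_2&=\text{the closed $r$-neighborhood of }\{-6\le t\le P+3,\ |b|\le1\}.
\end{align*}
The set $\Omega=\Omega_0\cup\Omega_1\cup\Omega_2$ is compact, and $f=f_0$ outside $\Omega_0\cup\Omega_1$. Call a point \emph{escaping} if it is outward and not in $\Omega_0$.

\begin{lemma}\label{l.passage}
For large $P$ the following hold.
\begin{enumerate}
\item If $q$ is escaping, then $q\notin\Omega_1$, $f(q)\notin\Omega$, and the $\frac1{10}$-ball about $f(q)$ consists of escaping points.
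\item If $q\in\cW\setminus Q$, then $q$ or $f(q)$ is escaping.
\item If $q_0\in\Omega$ and none of the points $q_i=f^i(q_0)$, $0\le i\le m$, is escaping, then $q_i\in\Delta$ for $4\le i\le m-3$.
\end{enumerate}
Consequently a forward orbit visits $\Omega\setminus\Delta$ at most $8$ times.
\end{lemma}

\begin{proof}
(1) By \eqref{e.radial}, $Bk(q)$ is $C$-radial. It is far from $o$ when $R_0$ is large, so $\tau(Bk(q))\ge20$. Hence $q\notin\Omega_1$ and $f(q)=\cG_PBk(q)$. This point is at distance at least $P+20$ from $o$, and it points almost exactly away from $o$.

For the rest, note that every point of $\Omega_2$, and in particular of $\cW$, is escaping or lies in $\Omega_0$. Also $f(\Omega_1)\subset\Omega_2$. If $q\in\Omega_0$, then $F(q)$ lies in a bounded set independent of $P$. So either $f(q)$ is escaping, or $F(q)\in\cS_P$. In the second case $f(q)\in\cW$, and if $q\in\cW$ then $q\in Q$ by (F3). This proves (2).

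In (3), we get $q_1\in\Omega_0$, then $q_i\in\cW$ for $2\le i\le m$, and then $q_i\in Q$ for $2\le i\le m-1$. Now apply \eqref{e.fF} and (F2). We obtain $q_i\in\cR$ for $3\le i\le m-1$, then $|x(q_i)|<3$ for $3\le i\le m-2$, and $y(q_i)=0$ for $4\le i\le m-1$. This proves (3).

Starting from the first visit to $\Omega$, the only possible visits to $\Omega\setminus\Delta$ are the first four points, the first escaping point, and the three points before it.
\end{proof}

\section{The closed manifolds}\label{s.closed}

Fix $P$, large enough for \S\ref{s.model} and for the counting in \S\ref{s.minimal}. Lemma \ref{l.covers} gives two regular finite covers $N_1,N_2$ of $N$, which are unit tangent bundles of surfaces of coprime genera $g_1,g_2$, and to which $Bk$ descends. Each has two \emph{marked fibers}: the fiber over $o$, and its image under a deck transformation commuting with $Bk$. So the map $f_0$ has the same expression near both. The injectivity radii of the surfaces and the distance between the marked fibers can be as large as we wish. We express this by saying that \emph{the covers are large}.

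Arrange $2a_1$ copies of $N_1$, followed by $2a_2$ copies of $N_2$, in a row or in a cycle. These are the \emph{sheets}. Join consecutive sheets by a neck as in \S\ref{ss.neck}, using each marked fiber at most once. Call the result $M$.

\begin{lemma}\label{l.topology}
The manifold $M$ is diffeomorphic to $\Sigma_g\times S^1$, where $g=2(a_1g_1+a_2g_2)$ for a row, and $g$ is one larger for a cycle. Every sufficiently large $g$ occurs.
\end{lemma}

\begin{proof}
Cutting a sheet along the annulus $\{t=0,\,|b|\le\frac14\}$ amounts to removing a tubular neighborhood of a fiber. The gluing map $(t,b,z)\mapsto(-t,-b,z)$ of the boundary torus is isotopic to the identity. So $M$ is the fibered connected sum of the sheets, with the same orientation of the fibers and alternating orientations of the bases. It is an oriented circle bundle over an orientable surface of the stated genus. Its Euler number is the alternating sum of the Euler numbers of the sheets, which is zero. The last claim holds because $g_1$ and $g_2$ are coprime.
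\end{proof}

Outside a compact subset of $\hM$, the maps $\kappa'$, $B_R$, $J'$, $L$, $\Psi$ equal $k$, $B$, $\mathrm{id}$, $\mathrm{id}$, $\cG_P$. So when the covers are large they define maps of $M$, each a diffeomorphism or approximable. Their composition is an approximable map $f\colon M\to M$. The cones $\cC$ and the form $\alpha$ are defined on $M$, and $Df(\overline\cC)\subset\cC$. We keep the notation $\Omega_i$, $\Omega$, $\Delta$ for the unions over all necks.

The number $\mathsf L=\sup\|Df\|+1$ does not depend on the covers. Fix $\delta_0>0$ such that
\begin{equation}\label{e.delta}
\mathsf L^{2\delta_0}\,10^{-(1-2\delta_0)}<1 .
\end{equation}
Then fix $0<j<\frac12$ with $(2j)^{\delta_0}\mathsf L^3<1$, and let $Z=\{|\det Df|<j\}$. By \eqref{e.F0}, $Z$ is a neighborhood of $\Delta$.

\begin{proposition}\label{p.PH}
Suppose that the covers are large. Then every diffeomorphism $f'$ sufficiently $C^1$-close to $f$ has a partially hyperbolic splitting $E^{cs}\oplus E^u$, with $E^u$ spanned by vectors of $\cC$. In any sufficiently long orbit segment of $f'$, the proportion of points in $\Omega\setminus Z$ is at most $\delta_0$.
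\end{proposition}

\begin{proof}
By compactness, $Df'(\overline\cC)\subset\cC$, and the images have uniformly bounded diameter for the Hilbert metrics of the fibers of $\cC$. So $Df'$ contracts these metrics uniformly. By the cone criterion (see \cite[Appendix B]{BDV}), $f'$ has a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ spanned by vectors of $\cC$.

For $v\in\overline\cC$, the ratio $\alpha(Dfv)/\alpha(v)$ is at least $ce^P\ge2$ outside $\Omega$, and at least $1.04$ on $\Delta$. It is everywhere at least some $c_P\in(0,1)$ which does not depend on the covers. Fix $m_0>8/\delta_0$ such that $(c_P/2)^8\,1.02^{m_0-8}>2$.

When the covers are large, an orbit segment of length $m_0$ starting in $\Omega$ stays in a region of $M$ identified with a region of $\hM$. By Lemma \ref{l.passage}, any $m_0$ consecutive points of an orbit of $f$ include at most $8$ points of $\Omega\setminus\Delta$. Let $Z'\subset Z$ be an open neighborhood of $\Delta$ on which the ratio is at least $1.03$. Since $\Omega\setminus Z'$ is compact, any $m_0$ consecutive points of an orbit of $f'$ include at most $8$ points of $\Omega\setminus Z'$. This gives both the expansion of $E^u$ and the last claim.
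\end{proof}

\section{Minimality of the unstable foliation}\label{s.minimal}

Let $f'$ be a diffeomorphism close to $f$. In this section a \emph{saturated set} is a non-empty closed union of unstable leaves of $f'$. We also write $G$ for the preimages of $G$ in $T$ and in the sheets.

\subsection{Contraction towards saturated sets}

\begin{lemma}\label{l.contract}
Let $\Lambda$ be saturated, and let $q\notin\Omega_0\cup\Omega_1$ be within distance $r$ of $G$. If $d(q,\Lambda)\le2r$, then $d(f'(q),f'(\Lambda))\le d(q,\Lambda)/10$.
\end{lemma}

\begin{proof}
Unstable leaves are $K$-steep. So $\Lambda$ meets the disk $D\subset\cF_1(q)$ of radius $C_{\cF}\,d(q,\Lambda)$ about $q$. For small $r$, the set $Bk(D)$ has diameter less than $\frac1{100}$ in its leaf of $\cF$. Since $q\notin\Omega_1$, \eqref{e.coframe} shows that $Bk(D)$ misses $\cS_P$. So $f=f_0$ on $D$. By Lemma \ref{l.B}(2), $f_0|_D$ has Lipschitz constant at most $1/(20C_{\cF})$ for large $P$. Hence $f'|_D$ has Lipschitz constant at most $1/(10C_{\cF})$.
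\end{proof}

\subsection{Density in one sheet}
Fix $x_0\in G\subset T$. For an arc $I\subset T$ and a point $y\in T$, let $\Gamma(I,y)$ be the set of $a\in\Gamma$ such that $f_0(I)$ passes within $r/2$ of $ay$.

\begin{lemma}\label{l.long}
There is a finite generating set $\mathfrak S$ of $\Gamma$, independent of $P$, such that the following holds for large $P$ and every $K$-steep arc $I$ of length $r$.
\begin{enumerate}
\item For every $y$, the set $\Gamma(I,y)$ has at least $ce^P$ elements.
\item For every $s\in\mathfrak S$, there is $a$ such that $a$ and $as$ both lie in $\Gamma(I,x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $f_0(I)$ has length at least $ce^P$ and is $K_1e^{-P}$-unstable. So its subarcs of any fixed length converge to horocycle arcs as $P\to\infty$. By minimality of the horocycle flow on $N$, every subarc of some fixed length passes within $r/2$ of $\Gamma y$. A passage near $ay$ crosses the leaf $\cF(ay)$. As $r$ is small, $k(I)$ meets each leaf of $\cF$ in $T$ at most once, and so does $f_0(I)$. Hence distinct passages give distinct elements $a$. This proves (1).

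Let $D$ be the open $r/4$-ball about $x_0$. By minimality, the saturations by unstable horocycles of the translates of $D$ cover the connected space $T$. So $\Gamma$ is generated by the elements $s$ such that an unstable horocycle arc joins $D$ to $sD$. Let $\mathfrak S$ be a finite generating set of such elements. For large $P$, the curve $f_0(I)$ follows a translate of each of the corresponding arcs to within $r/4$. This proves (2).
\end{proof}

Fix a sheet, with deck group $\bar\Gamma$ over $N$. The covers are large, so the sets $\Gamma(I,y)$ inject into $\bar\Gamma$. Say that a saturated set is \emph{free} in the sheet if it contains an unstable arc of length $r$ which lies in this sheet and misses $\Omega_0\cup\Omega_1$.

\begin{proposition}\label{p.sheet}
If $\Lambda$ is free in a sheet, then for all $n\ge|\bar\Gamma|+2$ the set $\Lambda_n=f'^n(\Lambda)$ passes within $r$ of every point of this sheet outside $\Omega_2$.
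\end{proposition}

\begin{proof}
Let $\cA_n$ be the set of $\gamma\in\bar\Gamma$ such that $\gamma x_0\notin\Omega_0$ and $d(\gamma x_0,\Lambda_n)\le r$. Applying Lemma \ref{l.long}(1) to the given arc of $\Lambda$, we get $|\cA_1|\ge ce^P$.

Let $I$ be an unstable horocycle arc of length $r$ through $x_0$. For $y\in T$ and $a\in\Gamma(I,y)$, choose $q_a\in I$ with $d(f_0(q_a),ay)\le r/2$. Since $f_0\gamma=\varphi_*(\gamma)f_0$, Lemma \ref{l.contract} gives
\begin{equation}\label{e.transfer}
\gamma\in\cA_n\ \text{ and }\ \gamma q_a\notin\Omega_0\cup\Omega_1\quad\Longrightarrow\quad d(\varphi_*(\gamma)ay,\Lambda_{n+1})\le r,
\end{equation}
provided that $\varphi_*(\gamma)ay$ is not within $r$ of a slit.

For fixed $a$, at most $CP$ elements $\gamma$ have $\gamma q_a\in\Omega_0\cup\Omega_1$. Indeed, $\Omega_0$ has bounded size. If $\gamma q_a\in\Omega_1$, then $\varphi_*(\gamma)$ moves a fixed geodesic segment of length $P+C$ to within bounded distance of one of the two marked points. Taking $y=x_0$, we conclude that
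\begin{equation}\label{e.almost}
|\varphi_*(\cA_n)a\setminus\cA_{n+1}|\le CP\qquad\text{for all }a\in\Gamma(I,x_0).
\end{equation}

Suppose that $|\cA_n|\ge ce^P$ and $|\cA_{n+1}|\le|\cA_n|$. Since $|\varphi_*(\cA_n)a|=|\cA_n|$, the two sets in \eqref{e.almost} have symmetric difference at most $2CP$. By Lemma \ref{l.long}(2), $|\cA_{n+1}s\,\triangle\,\cA_{n+1}|\le4CP$ for all $s\in\mathfrak S$. By Lemma \ref{l.iso}, either $\cA_{n+1}$ or its complement has at most $C'P$ elements, with $C'$ independent of $P$. For large $P$ it must be the complement, because $|\cA_{n+1}|\ge ce^P-CP$.

So at each step either $|\cA_n|$ increases, or the complement of $\cA_{n+1}$ has at most $C'P$ elements. It follows that $|\bar\Gamma\setminus\cA_n|\le C'P$ for all $n\ge|\bar\Gamma|+1$.

Now let $y\in T$ project to a point of the sheet outside $\Omega_2$. For $a\in\Gamma(I,y)$ put $\gamma=\varphi_*^{-1}(a^{-1})$. This gives at least $ce^P$ distinct elements of $\bar\Gamma$. All but $CP$ of them satisfy $\gamma\in\cA_n$ and $\gamma q_a\notin\Omega_0$. None satisfies $\gamma q_a\in\Omega_1$, because $f_0(\gamma q_a)$ is within $r/2$ of $y$ and $y\notin\Omega_2$. By \eqref{e.transfer}, $d(y,\Lambda_{n+1})\le r$.
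\end{proof}

\subsection{Crossing the necks}

\begin{proposition}\label{p.dense}
Every saturated set passes within $r$ of every point of $M\setminus\Omega_2$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be saturated, and put $\Lambda_n=f'^n(\Lambda)$. By Lemma \ref{l.passage}(1), and since $f'$ is close to $f$, we have the following. If $q\in\Lambda\cap\Omega$ and $f^i(q)$ is escaping for some $i\le10$, then $\Lambda_{i+1}$ is free in the sheet containing $f^i(q)$.

We first show that some $\Lambda_n$ with $n\le10$ is free in some sheet. This is clear if $\Lambda$ misses $\Omega$. Otherwise take $q\in\Lambda\cap\Omega$. By Lemma \ref{l.passage}(3), either one of $q,\dots,f^7(q)$ is escaping, and we are done, or $f^4(q)\in\Delta$. In the second case, by Proposition \ref{p.local}, $\Lambda_4$ contains a point $q'\in\cR$ with $|x|=\frac72$. By \eqref{e.fF} and (F2), $f(q')\notin A$. So $f(q')$ is escaping or lies in $\cW\setminus Q$. By Lemma \ref{l.passage}(2), $f(q')$ or $f^2(q')$ is escaping, and we are done again.

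Next, suppose that a saturated set passes within $r$ of every point of a sheet outside $\Omega_2$, and consider a neck of this sheet. For small $r$, the points with $t=-7$ and $b=0$ are outside $\Omega_2$. So the set contains a point $q$ very close to them. The map $L$ is the identity there, and $\kappa$ changes $b$ by less than $2h$. So $f(q)$ lies in the same sheet, with $-3\le t\le-1$ and $|b|\le\frac1{10}$. By (L1), the next application of $L$ carries it through the slit and out of $\cS$. Hence $f^2(q)$ is escaping in the adjacent sheet, and the third iterate of the set is free in that sheet.

Combining these two steps with Proposition \ref{p.sheet}, we find $n_1$, independent of $\Lambda$, such that $\Lambda_{n_1}$ passes within $r$ of every point of $M\setminus\Omega_2$. Applying this to $f'^{-n_1}(\Lambda)$ proves the proposition.
\end{proof}

\section{Proof of Theorems \ref{t.A} and \ref{t.B}}

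Fix large covers. How large they must be does not depend on the number of sheets. By Lemma \ref{l.topology}, for every sufficiently large $g$ we obtain a map $f$ of $M=\Sigma_g\times S^1$. Since $f$ is approximable, the diffeomorphisms $f'$ in a small $C^1$-neighborhood of $f$ form a non-empty open set, which contains $C^\infty$ diffeomorphisms. They are partially hyperbolic by Proposition \ref{p.PH}. We may assume that $\|Df'\|\le\mathsf L$ everywhere, and that $|\det Df'|\le2j$ on $Z$.

Let $\Lambda$ be saturated. We show that $\Lambda=M$. Consider the set of points $q$ such that at least $\delta_0n$ of the points $f'^{-1}(q),\dots,f'^{-n}(q)$ lie in $Z$. It is the image under $f'^n$ of a set on which
\[ |\det Df'^n|\le\big((2j)^{\delta_0}\mathsf L^3\big)^n . \]
So its volume decays exponentially. By the Borel--Cantelli lemma and Proposition \ref{p.PH}, for almost every $q$ and all large $n$, at most $2\delta_0n$ of these $n$ points lie in $Z\cup\Omega$.

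A point outside $Z\cup\Omega$ belongs to $G$, by Lemma \ref{l.B}(1). It is within $r$ of every saturated set, by Proposition \ref{p.dense}. So Lemma \ref{l.contract} applies to it. Put $d_i=d(f'^{-i}(q),f'^{-i}(\Lambda))$. Then $d_{i-1}\le d_i/10$ when $f'^{-i}(q)\notin Z\cup\Omega$, and $d_{i-1}\le\mathsf L\,d_i$ always. For almost every $q$ and all large $n$, this gives
\[ d(q,\Lambda)\le\big(\mathsf L^{2\delta_0}\,10^{-(1-2\delta_0)}\big)^n\operatorname{diam}M . \]
By \eqref{e.delta}, $q\in\Lambda$. As $\Lambda$ is closed, $\Lambda=M$.

Thus the unstable foliation of $f'$ is minimal. Given non-empty open sets $O_1$ and $O_2$, every sufficiently long unstable arc meets $O_2$, and $f'^n(O_1)$ contains such an arc for all large $n$. So $f'$ is topologically mixing. This proves Theorem \ref{t.B}, and Theorem \ref{t.A} follows. \qed

\appendix

\section{Finite covers of surfaces}

\begin{lemma}\label{l.covers}
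For every $R$ there are characteristic subgroups $\Gamma_1,\Gamma_2$ of finite index in $\Gamma$, such that the surfaces $\Gamma_i\backslash\HH$ have coprime genera and injectivity radius greater than $R$. Moreover, each $\Gamma/\Gamma_i$ contains an element fixed by $\varphi_*$ which moves the image of $o$ by more than $R$.
\end{lemma}

\begin{proof}
As $\varphi$ is pseudo-Anosov, $\gamma^{-1}\varphi_*(\gamma)\ne1$ for all $\gamma\ne1$. By residual finiteness, there is a characteristic subgroup $\Gamma_1$ of finite index with three properties. Its quotient surface has injectivity radius greater than $R$. It lies in the kernel of $\Gamma\to H_1(\Sigma;\Z/2)$. It contains no element $\gamma^{-1}\varphi_*(\gamma)$ with $\gamma\neq1$ and $d(o,\gamma o)\le R$.

Let $g_1$ be the genus of $\Gamma_1\backslash\HH$, and let $\Gamma_2$ be the intersection of $\Gamma_1$ with the kernel of $\Gamma\to H_1(\Sigma;\Z/g_1)$. It has the same three properties. Its index is divisible by $g_1$, so $g_2\equiv1\pmod{g_1}$.

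If $\varphi_*$ fixed no non-trivial element of $\Gamma/\Gamma_i$, then $\gamma\mapsto\gamma^{-1}\varphi_*(\gamma)$ would be a bijection of this finite group. This is impossible, because $\varphi$ acts trivially on its quotient $H_1(\Sigma;\Z/2)$. By the third property, a non-trivial fixed element moves the image of $o$ by more than $R$.
\end{proof}

\begin{lemma}\label{l.iso}
Given a finite generating set $\mathfrak S$ of $\Gamma$, there is $C$ with the following property. Let $\bar\Gamma$ be the deck group of a regular finite cover of $\Sigma$ with injectivity radius greater than $Cm$. Suppose that $\cA\subset\bar\Gamma$ satisfies $|\cA s\,\triangle\,\cA|\le m$ for all $s\in\mathfrak S$. Then $\cA$ or its complement has at most $Cm$ elements.
\end{lemma}

\begin{proof}
Let $D$ be a compact fundamental polygon for $\Gamma$. Its side pairings are words of bounded length in $\mathfrak S$. So the boundary of $\bigcup_{\gamma\in\cA}\gamma D$ is a graph of total length at most $Cm$. Each component of this graph lies in an embedded hyperbolic disk. By the hyperbolic isoperimetric inequality, the regions which it encloses have total area at most its length. After removing the graph and all these regions, what remains of the surface is connected. So all the polygons that remain belong to $\cA$, or none does.
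\end{proof}

\begin{thebibliography}{BGHP}

\bibitem[BFFP]{BFFP} T. Barthelm\'e, S. Fenley, S. Frankel and R. Potrie, \emph{Partially hyperbolic diffeomorphisms homotopic to the identity in dimension 3, Part II: Branching foliations}, Geom. Topol. \textbf{27} (2023); arXiv:2008.04871.

\bibitem[BFP]{BFP} T. Barthelm\'e, S. Fenley and R. Potrie, \emph{Collapsed Anosov flows and self orbit equivalences}, Comment. Math. Helv. \textbf{98} (2023); arXiv:2008.06547.

\bibitem[BD]{BD} C. Bonatti and L. J. D\'iaz, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. \textbf{143} (1996).

\bibitem[BDP]{BDP} C. Bonatti, L. J. D\'iaz and E. Pujals, \emph{A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources}, Ann. of Math. \textbf{158} (2003).

\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

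\bibitem[BGHP]{BGHP} C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms III: abundance and incoherence}, Geom. Topol. \textbf{24} (2020), 1751--1790.

\bibitem[BGP]{BGP} C. Bonatti, A. Gogolev and R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms II: stably ergodic examples}, Invent. Math. \textbf{206} (2016).

\bibitem[BV]{BV} C. Bonatti and M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. \textbf{115} (2000).

\bibitem[BM]{BM} J. Bowden and T. Massoni, \emph{Topological invariance of Liouville structures for taut foliations and Anosov flows}, with an appendix by T. Barthelm\'e, S. Fenley and R. Potrie, arXiv:2510.15325.

\bibitem[CB]{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

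\bibitem[DPU]{DPU} L. J. D\'iaz, E. Pujals and R. Ures, \emph{Partial hyperbolicity and robust transitivity}, Acta Math. \textbf{183} (1999), 1--43.

\bibitem[FP]{FP} S. Fenley and R. Potrie, \emph{Partially hyperbolic diffeomorphisms, ergodicity, and transverse foliations in dimension 3}, arXiv:2510.15176.

\bibitem[Gh]{Gh} \'E. Ghys, \emph{Flots d'Anosov sur les 3-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems \textbf{4} (1984).

\bibitem[HP]{HP} A. Hammerlindl and R. Potrie, \emph{Partial hyperbolicity and classification: a survey}, Ergodic Theory Dynam. Systems \textbf{38} (2018); arXiv:1511.04471.

\bibitem[HPS]{HPS} A. Hammerlindl, R. Potrie and M. Shannon, \emph{Seifert manifolds admitting partially hyperbolic diffeomorphisms}, J. Mod. Dyn. \textbf{12} (2018); arXiv:1701.01196.

\bibitem[He]{He} G. A. Hedlund, \emph{Fuchsian groups and transitive horocycles}, Duke Math. J. \textbf{2} (1936).

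\bibitem[HHU]{HHU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A non-dynamically coherent example on $\mathbb T^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016).

\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{Contributions to the stability conjecture}, Topology \textbf{17} (1978).

\bibitem[Po]{Po} R. Potrie, \emph{Robust dynamics, invariant structures and topological classification}, Proceedings of the ICM, 2018; arXiv:1802.05291.

\end{thebibliography}

\end{document}
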